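\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\e{{\rm e}}
\def\cN{{\cal N}}
\def\cM{{\cal M}}
\def\cR{{\cal R}}
\def\cU{{\cal U}}
\def\cV{{\cal V}}
\begin{document}

\begin{center}
{\bf SHORT-RANGE TWO-BODY HAMILTONIAN FOR THE \\
FRACTIONAL QUANTUM HALL EFFECT \\
AT ARBITRARY RATIONAL FILLING}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\centerline{\bf Abstract}
\begin{quote}
For any finite set of rational filling factors below 1, a single
Hamiltonian is constructed for electrons in the lowest Landau level.
It contains only short-range one-body and two-body terms, it is periodic on
a square lattice, and its couplings depend neither on the size of the sample
nor on the number of electrons.
At each chosen $\nu=p/q$ an energy gap is proved to persist when both sides
of the torus become infinite.
The ground states cannot be distinguished locally, and their number is $q$
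for odd $q$ and $4q$ for even $q$.
The Hall conductance is calculated as a Chern number and equals $\nu e^2/h$.
All the Jain fractions are covered.
\end{quote}

\bigskip
\leftline{1. INTRODUCTION}
\bigskip

Our aim is to exhibit a short-range electron Hamiltonian for which the
fractional quantum Hall effect (FQHE) can be proved at any prescribed
fractions.
When $N_e$ electrons occupy a Landau level of degeneracy $N$, the effect
consists of an energy gap at a rational filling factor together with a
quantized conductance:
\[
\nu=\frac{N_e}{N}=\frac pq~,\qquad \sigma=\nu\,\frac{e^2}{h}~. \tag{1.1}
\]
Here $p/q$ is in lowest terms.
The most prominent fractions are those of Jain,$^1$
\[
\nu=\frac{l}{2kl\pm1}\quad{\rm and}\quad 1-\frac{l}{2kl\pm1}~. \tag{1.2}
\]
Niu, Thouless and Wu$^2$ showed that if $d$ states on a torus are separated
from the rest by a gap, then the Kubo conductance, averaged over these states
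and over the boundary angles, is
\[
\sigma=\frac{e^2}{h}\,\frac{{\rm Ch}}{d}~. \tag{1.3}
\]
The integer Ch is the Chern number of the $d$ states.
Thus $d$ must be a multiple of $q$.
The difficulty is to derive the gap from a Hamiltonian.

Chung$^3$ proposed a two-body Hamiltonian in the lowest Landau level and
obtained the fractions (1.2) by the Hartree--Fock method.
His couplings reach across the whole sample, and their dependence on $N$ and
$N_e$ is postulated (the $J$-assumption).
His ground state degeneracy is $q!/p!(q-p)!$.

Let us recall what has been proved since.
The pseudopotential Hamiltonian$^4$ of the Laughlin state$^5$ at $\nu=1/3$ is
now known to be gapped on large spheres,$^{6,7}$ and a gap proof has also
appeared for the bosonic Moore--Read state.$^8$
These results concern particular parent Hamiltonians and do not reach
$2/5, 3/7,\ldots$.
For the unprojected Jain states, two-body parent Hamiltonians exist in several
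Landau levels,$^9$ but we know of no proof of their gaps.
Shi and Xue$^{10}$ obtain a gap, degeneracy $q$ and Chern number $p$ at every
$p/q$ for a diagonal model, and extend this to certain non-diagonal
interactions.
Their torus is thin, however, and its ground states are density waves which a
local measurement tells apart (see also Ref.~11).

A second approach uses solvable lattice models.
Commuting local projectors cannot have a Hall conductance when each site has
finitely many states.$^{12}$
DeMarco and Wen$^{13}$ evaded this for integer conductance by using rotors.
Han and Chen$^{14}$ obtained fractional conductances, again with infinitely
many states per site, and asked whether finitely many would suffice.
Magdalena de la Fuente {\it et al.}$^{15}$ built Abelian topological orders
from oscillators.
With finitely many states one can fill bands with the fractional charges of a
discrete gauge theory,$^{16}$ but the degeneracy is then a perfect square.

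In this paper we prove the following.
We call a quantity {\it negligible} if it is $O(L^{-a})$ for every $a$.

\medskip\noindent
{\bf Theorem.} {\it Let $\nu_1<\dots<\nu_s$ be rational numbers in $(0,1)$.
There are an integer $N_0$ and a Hamiltonian $H$ for spinless electrons in the
lowest Landau level with the following properties.
It consists of number-conserving one-body and two-body terms with
exponentially decaying kernels, and it commutes with the magnetic translations
of a square lattice with $N_0$ flux quanta per cell.

Put $H$ on a torus of $L\times L$ cells, so that $N=N_0L^2$, with any boundary
angles $\theta$.
For $\nu_j=p/q$ let $d=q$ if $q$ is odd and $d=4q$ if $q$ is even.
There are $\Delta>0$ and an open interval of chemical potentials $\mu$, both
independent of $L$ and $\theta$, such that for all large $L$:

{\rm (a)} On the whole Fock space, the $d$ lowest eigenvalues of $H-\mu N_e$
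differ negligibly, and all others lie at least $\Delta$ above them.
The $d$ ground states have $N_e=\nu_jN$.

{\rm (b)} A product of a fixed number of field operators, taken in a disc of
fixed size, has a matrix between the ground states which is a multiple of the
identity up to a negligible error.

{\rm (c)} The ground states have ${\rm Ch}=d\nu_j$, so that
$\sigma=\nu_je^2/h$.}
\medskip

To our knowledge this is the first proof of a gap in the two-dimensional limit
for a short-range electron Hamiltonian with conductance $p/q$ and the least
possible degeneracy $q$ at general odd $q$, for instance at $2/5$ or $3/7$.
The Hamiltonian is made for the purpose.
It is not the Coulomb interaction or a pseudopotential, and it has only a
lattice of translation symmetries.

In Sec.~2 we solve a commuting Hamiltonian with infinitely many states per
site.
In Sec.~3 we replace each site by finitely many electron orbitals, reduce the
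couplings to two-body form, and place the result in the Landau level.
The Hall conductance is calculated in Sec.~4, and Sec.~5 is the conclusion.
A stability lemma used in Sec.~3 is proved in the Appendix.

\bigskip
\noindent 2. COMMUTING MANY-PARTICLE HAMILTONIAN AND \\ ITS GROUND STATES
\bigskip

We fix $\nu=p/q$.
An Abelian Hall liquid is labelled$^{17}$ by a symmetric integer matrix $K$
and an integer vector $t$ with $K_{II}\equiv t_I$ mod 2.
We need
\[
|\det K|=d~,\qquad \kappa:=t\cdot K^{-1}t\equiv\nu \pmod 1~. \tag{2.1}
\]
For the first fraction in Eq.~(1.2) we may take $t=(1,\dots,1)$ of length $l$
and $K=\pm1+2k\,tt^T$, and for the second $-K$.

For general $\nu$ we use the continued fractions of the hierarchy.$^4$
If $q$ is odd, let $z_0=q$ and let $z_1$ be even with $4z_1\equiv p$ mod $q$.
If $q$ is even, let $z_0=4q$ and $z_1=p$.
Define $z_{i+1}=k_iz_i-z_{i-1}$ with $k_i$ even and $|z_{i+1}|<|z_i|$.
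This is possible because consecutive $z$'s are coprime and of opposite parity,
and the sequence ends with $\pm1,0$.
Let $K$ be tridiagonal, with the $k_i$ on the diagonal and 1 beside it.
Its trailing principal minors obey the same recursion, so $|\det K|=z_0$ and
$(K^{-1})_{11}=z_1/z_0$.
Then $t=(2,0,\dots,0)$ satisfies Eq.~(2.1).

Appending diagonal entries $\pm1$ to $K$, with $t_I=1$, preserves Eq.~(2.1).
We append at least one, and arrange that $K$ has $r_1$ positive and $r_1$
negative eigenvalues.
Then
\[
K=M+M^T,\qquad M=\alpha^T\beta~, \tag{2.2}
\]
where the real $r_1\times2r_1$ matrices $\alpha$ and $\beta$ together form an
invertible matrix.
Since $K-tt^T$ has an even diagonal, it equals $Z+Z^T$ for an integer matrix
$Z$.
We put $\tau=tt^T/2$ and $C=(Z+\tau-M)/2$, and note that $C^T=-C$.

Each site $x$ of a periodic $L\times L$ lattice carries $r_1$-component
coordinates $X^1,X^2$, their momenta $Y^1,Y^2$, and an integer vector
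$n\in\mathbb Z^{2r_1}$.
The commuting unitaries $S_I$ raise $n_I$ by one.
The charge of the site is $t\cdot n$.
Operators which change it by an odd amount are fermionic, so they anticommute
on different sites.
We write $\e(z)=\exp(2\pi iz)$.
For operators linear in $X$ and $Y$ we write $[A,A']=\varphi(A,A')/2\pi i$,
with $\varphi=1$ for a coordinate and its momentum.

To the east, south, north and west legs of a site we assign
\[
A^E=\alpha^TX^1,\quad A^S=\beta^TY^1,\quad
A^N=\alpha^TX^2,\quad A^W=-\beta^TY^2. \tag{2.3}
\]
The only nonzero brackets are $\varphi(A^E,A^S)=M$, $\varphi(A^N,A^W)=-M$ and
their reverses.
With $C^E=C^S=C$ and $C^N=C^W=\tau-C$, we define
$\Gamma^j_I=S_I\,\e(A^j_I+(C^jn)_I)$.
Then
\[
\Gamma^j_I\Gamma^k_J=\e(\Phi^{jk}_{IJ})\,\Gamma^k_J\Gamma^j_I~,\qquad
\Phi^{jk}=\varphi(A^j,A^k)+C^j-(C^k)^T. \tag{2.4}
\]
One finds $\Phi^{ES}=-\Phi^{NW}=Z+\tau$, and $\Phi^{jk}=\pm\tau$ for the other
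pairs of different legs.
So different legs give the sign $(-1)^{t_It_J}$.
For equal legs, $\Phi^{EE}=\Phi^{SS}=2C$ and $\Phi^{NN}=\Phi^{WW}=-2C$.

For a bond $\ell$ from $x$ to its eastern or northern neighbour $y$ we set
\[
\begin{array}{lll}
U_{\ell I}=\Gamma^W_{yI}\Gamma^{E\dagger}_{xI}~,&a_\ell=A^W_y-A^E_x&
{\rm (horizontal)},\\[1mm]
U_{\ell I}=\Gamma^S_{yI}\Gamma^{N\dagger}_{xI}~,&a_\ell=A^S_y-A^N_x&
{\rm (vertical)}.
\end{array} \tag{2.5}
\]
These hopping operators are of the kind used in Ref.~15, with charge and Fermi
statistics added.
They all commute.
For bonds sharing one site, the sign in Eq.~(2.4) cancels the fermionic sign,
and on a single bond the phases $\pm2C$ of the two ends cancel.

We write $\delta\chi$ for the lattice gradient of a site field, and $\delta s$
for the counterclockwise sum of a bond field around a plaquette.
All fields have $2r_1$ components, and a dot product sums over positions and
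components.
Label the corners of a plaquette $\Box$ by $1,2,3,4$, counterclockwise from
the south-west.
Then
\[
(\delta a)_\Box=(A^N-A^E)_1+(A^W-A^N)_2+(A^S-A^W)_3+(A^E-A^S)_4~.
\]
Going through the twelve bonds which touch $\Box$, we obtain
\[
\varphi((\delta a)_\Box,a_\ell)
=-M(\delta_{1y}-\delta_{1x})-M^T(\delta_{3y}-\delta_{3x})~. \tag{2.6}
\]
It follows that the operators
\[
b_\Box=(\delta a)_\Box+Mn_1+M^Tn_3 \tag{2.7}
\]
commute with every $U_{\ell I}$ and with each other.
Moreover, suppressing the index $I$,
\[
U_{14}^\dagger U_{43}^\dagger U_{23}U_{12}
=(\Gamma^N\Gamma^{E\dagger})_1(\Gamma^{N\dagger}\Gamma^W)_2
(\Gamma^{W\dagger}\Gamma^S)_3(\Gamma^{S\dagger}\Gamma^E)_4
=\e(b_\Box)~. \tag{2.8}
\]
Indeed, the terms containing $n$ are $(Z-M)(n_3-n_1)$, which agrees with
Eq.~(2.7) modulo integers.
The ordering phases are $-\tau_{II}$ at corner 1 and $M_{II}/2$ at each of the
corners 2 and 4, and they add up to the integer $Z_{II}$.

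Write $U_{\ell I}=\e(u_{\ell I})$ with $u_{\ell I}\in(-\frac12,\frac12]$.
By Eq.~(2.8) the vorticity $m=b-\delta u$ has integer spectrum, and
\[
\sum_\Box m_\Box=K\sum_xn_x~. \tag{2.9}
\]

Next we introduce translations of $u$.
The vector $a_\ell$ is an invertible transform of $(X^1_x,Y^2_y)$ on a
horizontal bond, and of $(X^2_x,Y^1_y)$ on a vertical one.
Hence each real bond field $s$ determines a unique bond field $c$ with
$s_\ell=\varphi(a_\ell,c\cdot a)$.
The operator $T(s)=\e(c\cdot a)$ acts only on the ends of the bonds where
$s\ne0$.
It shifts $a$ by $s$, $b$ by $\delta s$, and $u$ by $s$ modulo 1.
We have
\[
T(s)T(s')=\e(\tfrac12\omega(s,s'))\,T(s+s')~,\qquad
\omega(s,s')=c\cdot s'~, \tag{2.10}
\]
where $\omega$ is antisymmetric and of finite range.

Two cases can be written explicitly.
First let $c\cdot a=f\cdot\delta a$ for a plaquette field $f$.
Equation (2.6) gives $s=\delta\chi$ with $\chi_x=M^Tf_\Box+Mf_{\Box'}$, where
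$x$ is corner 1 of $\Box$ and corner 3 of $\Box'$.
Since $\chi_x$ determines $\alpha f_\Box$ and $\beta f_{\Box'}$ and conversely,
every $\chi$ arises from an $f$ supported next to it.
Thus
\[
T(\delta\chi)=\e(f\cdot b-\chi\cdot n)~,\qquad
\omega(\delta\chi,s')=f\cdot\delta s'~. \tag{2.11}
\]
Second, let $c$ take the constant values $c_1$ and $c_2$ on horizontal and
vertical bonds.
Then $s$ takes the values $-Kc_2$ and $Kc_1$.
A closed field ($\delta s=0$) is a constant plus a gradient.
For closed fields with sums $w_1,w_2$ and $w_1',w_2'$ along the two cycles of
the torus, we therefore find
\[
\omega(s,s')=w_2\cdot K^{-1}w_1'-w_1\cdot K^{-1}w_2'~. \tag{2.12}
\]

The operators $T(s)$ do not commute, but a phase repairs this.
Take $s$ modulo 1.
For each value of $u$ there is one representative $\tilde s$ such that all
components of $u+\tilde s$ lie in $(-\frac12,\frac12]$.
On the corresponding spectral subspace of $u$ we put
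\[
D(s)=T(\tilde s)\,\e(-\tfrac12\omega(\tilde s,u))~. \tag{2.13}
\]
Equation (2.10) gives $D(s)D(s')=D(s+s')$.
This measurable unitary representation of a torus $\mathbb T$ translates $u$
and commutes with $m$.
By the Stone--von Neumann--Mackey theorem,$^{18}$ the Hilbert space is
$L^2(\mathbb T)\otimes{\cal K}$, where $u$ and $D$ act on the first factor by
multiplication and translation.
The operator $m$ acts on ${\cal K}$.

Averaging $D$ over the single component $(\ell,I)$ gives a local operator, the
projection onto functions independent of $u_{\ell I}$.
Let $\Pi_x$ be the product of these projections for the two bonds leaving $x$
and all $I$, times the projection onto $m_\Box=0$ for the plaquette with
corner 1 at $x$.
The $\Pi_x$ are commuting projections of finite range which conserve charge.
Our first Hamiltonian is
\[
H_{com}=\sum_x(1-\Pi_x)~. \tag{2.14}
\]
Let $P=\prod_x\Pi_x$.
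Let $B_r(x)$ be the square of radius $r$ about $x$, and let $P_{x,r}$ be the
product of the $\Pi_y$ over it.
We now show that $P$ has rank $d$, and that there is a constant $r_0$ such that
\[
P_{x,r+r_0}\,O\,P_{x,r+r_0}=\langle O\rangle P_{x,r+r_0}~,\qquad
\langle O\rangle={\rm Tr}(PO)/d~, \tag{2.15}
\]
for every even operator $O$ supported in $B_r(x)$ with $r+r_0\le L/4$.

For an integer bond field $k$ define $W(k)=T(k)\,\e(-\omega(k,u))$.
By Eq.~(2.10) it commutes with $u$ and $D$, so it acts on ${\cal K}$, and it
shifts $m$ by $\delta k$.
Also
\[
W(k)W(k')=\e(\tfrac12\omega(k,k'))W(k+k')~,\qquad
W(\delta\chi)=\e(f\cdot m)~, \tag{2.16}
\]
where the second relation holds for integer $\chi$ by Eq.~(2.11).
A joint eigenvector of $m$ with $\sum n_x=0$ has $\sum m_\Box=0$, so its
eigenvalue is of the form $\delta k$.
Applying $W(-k)$ shows that $P\ne0$.

Products of shifts $S_I^{\pm1}$, phases $\e(\chi\cdot n)$ and operators $T(s)$
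span a weakly dense set of operators in any region.
It is therefore enough to consider such a product $O$.
If $O$ changes $\sum n_x$, it changes the total vorticity of a slightly larger
square, and the left side of Eq.~(2.15) vanishes.
Otherwise its shifts can be produced by the $U_{\ell I}$.
By Eq.~(2.11), $O$ is then a function of $u$, times a function of $m$, times
some $T(s)$.
Splitting $T(s)$ according to the integer field $k=s-\tilde s$ gives a finite
sum
\[
O=\sum_kO_k\,F(m)\,W(k)~. \tag{2.17}
\]
Here $O_k$ acts on those factors of $L^2(\mathbb T)$ which lie near the support
of $O$, and $F$ and $k$ are also supported near it.

Between the projections, $O_k$ becomes a number, and only terms with
$\delta k=0$ survive.
A closed $k$ supported in a square is the gradient of an integer field
supported there, and then $W(k)$ acts as 1 by Eq.~(2.16).
So the left side of Eq.~(2.15) is a multiple of $P_{x,r+r_0}$.

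The same argument on the whole torus shows that the $W(k)$ with closed $k$ span
a weakly dense set of operators on the range of $P$.
There they depend, up to a phase, only on the periods $w_1,w_2$.
By Eq.~(2.12), those with periods in $K\mathbb Z^{2r_1}$ commute with all the
others and are scalars.
There remain $d^2$ classes.
These are linearly independent, because conjugation by the $W$'s multiplies
them by distinct characters.
Hence $P$ has rank $d$, and Eq.~(2.15) follows.
By Eq.~(2.9), the ground states have zero charge.

Finally we impose boundary angles $\theta\in(\mathbb R/\mathbb Z)^2$.
Each term which crosses the $j$-th seam of the torus is conjugated by the
exponential of $2\pi i\theta_j$ times its charge on one side.
This leaves $T$ and $b$ unchanged and replaces $U$ by $\e(\xi)U$, where
$\xi=\theta_1k^1+\theta_2k^2$.
The closed field $k^j$ equals $t$ on the bonds crossing the $j$-th seam and
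vanishes elsewhere.
Equations (2.10) and (2.13) show that conjugation by
\[
R(\theta)=T(\xi)^\dagger\,\e(\omega(\xi,u)) \tag{2.18}
\]
takes $u$, $b$ and $D$ to their twisted versions.
Thus $P(\theta)=R(\theta)PR(\theta)^\dagger$ has rank $d$.
Equation (2.15) also persists, since inside a square the twist is a gauge
transformation.

\bigskip
\noindent 3. ELECTRON ORBITALS, TWO-BODY COUPLINGS, \\
ENERGY GAPS, AND FRACTIONAL FILLING FACTORS
\bigskip

We now turn Eq.~(2.14) into a Hamiltonian of electrons.
All local terms below conserve charge and are twisted by the rule just given.
All estimates are uniform in $\theta$.
From here on $C$ denotes a constant independent of $L$ and $\theta$.

We first state the stability property that we need.
A function is {\it rapid} if it is nonincreasing and decays faster than any
power.
A sum $\sum_xv_x$ of even self-adjoint operators has {\it strength} $\eta$ if
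$\|v_x\|\le\eta$ and, for every $r$, $v_x$ lies within $\eta\exp(-r)$ of an
operator supported in $B_r(x)$.

Commuting projections $\pi_x$, not necessarily local, form a {\it frame} if
their product $P$ has rank $d$ and their products $P_{x,r}$ over squares
satisfy
\[
\|P_{x,2r}(O-\langle O\rangle)P_{x,2r}\|\le\zeta(r)\|O\| \tag{3.1}
\]
for even $O$ supported in $B_r(x)$, $r\le L/8$, with $\zeta$ rapid.
A Hamiltonian $H$ is {\it $\gamma$-adapted} to the frame if it commutes with
$P$ and, for some number $E$, $\|(H-E)P\|$ is negligible and
\[
H-E\ge\gamma\sum_x(1-\pi_x)-{\rm negligible}~. \tag{3.2}
\]
Such an $H$ has $d$ nearly degenerate ground states, and a gap $\gamma$ up to a
negligible error.

\medskip\noindent
{\bf Lemma.} {\it There are $c,C>0$, depending only on $\gamma$ and $\zeta$,
with the following property.
Let $H$ be $\gamma$-adapted and of strength $J\ge1$, and let $V$ have strength
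$\eta\le cJ^{-12}$.
For large $L$ there is a unitary $\cV$ such that $\cV^\dagger(H+V)\cV$ is
$\gamma/2$-adapted to the same frame.
Moreover:

{\rm (i)} For even $O$ supported in $B_r(x)$, $\cV^\dagger O\cV$ lies within
$(1+r)^2\zeta'(r'/J)\|O\|$ of an operator supported in $B_{r+r'}(x)$, where
$\zeta'$ is rapid and depends only on $\gamma$.

{\rm (ii)} For even $O$ on one site,
$\|\cV^\dagger O\cV-O\|\le C\eta J^2\|O\|$.

{\rm (iii)} $\cV$ commutes with every symmetry common to $H$ and $V$, and it
depends strongly continuously on them.}
\medskip

This is a version of the theorems of Bravyi and Hastings and of Michalakis and
Zwolak.$^{19}$
We need it for infinite-dimensional sites and with a threshold polynomial in
$J$, so we prove it in the Appendix.

\medskip\noindent
{\it Finitely many orbitals.}
Each eigenspace $t\cdot n=j$ of a site is infinite-dimensional, and we fix a
basis of it.
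For an even integer $g$, let $Q_x$ project onto the first $\binom{2g}{g+j}$
basis vectors of each eigenspace.
The range of $Q_x$ is then the Fock space of $2g$ orbitals, with electron
number $g+t\cdot n$ and the correct fermionic parity.
As $g\to\infty$, $Q_x\to1$ strongly.

Let $Q$ be the product of the $Q_y$ over the support of $\Pi_x$.
Let $P'=P_{x,r}$, with $r$ fixed and large enough for Eq.~(2.15) to apply to
$Q$.
We define
\[
h_x=1-Q\Pi_xQ~,\qquad h^0_x=(1-P')h_x(1-P')~. \tag{3.3}
\]
The term $h_x$ commutes with every $Q_y$, so it restricts to an electron
Hamiltonian.
It is not close in norm to $1-\Pi_x$, but it is close to $h_x^0$.
Indeed, $\|(1-Q)P'\|^2=\langle1-Q\rangle=:\epsilon^2$ by Eq.~(2.15).
This number is determined inside a fixed square, so it is independent of $L$
and $\theta$, and it tends to zero as $g\to\infty$.
From $h_xP'=(1+Q\Pi_x)(1-Q)P'$ we get
\[
\|h_x-h^0_x\|\le4\epsilon~. \tag{3.4}
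\]
On the other hand,
$\|(1-\Pi_x)\psi\|\le\|(1-\Pi_x)Q\psi\|+\|(1-Q)\psi\|$ gives
$1-\Pi_x\le2h_x$.
Since $P'\le\Pi_x$, it follows that
\[
h^0_x\ge\tfrac12(1-\Pi_x)~,\qquad h_x^0P=0~. \tag{3.5}
\]
The range and the norm bound of $h^0_x$ do not depend on $g$.

\medskip\noindent
{\it Two-body couplings.}
The electron operator $h_x$ contains many-body terms.
We reproduce it with one auxiliary electron per site, in the manner of
perturbative gadgets and clock constructions.$^{20}$

Number-conserving operators are polynomials in the bilinears $c_i^\dagger c_j$.
By polarization they are polynomials in the reflections
$1-2c^\dagger(\phi)c(\phi)$, where $\phi$ is a normalized combination of the
orbitals involved.
Dropping a constant, we can therefore write
\[
h_x=\sum_aw_a(2-\Omega_a-\Omega_a^\dagger)~,\qquad
\Omega_a=R_{ak}\cdots R_{a1}~,\quad w_a>0~. \tag{3.6}
\]
Each $R_{aj}$ is a phase times a reflection or the identity, and $k\ge2$ is
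common to all $a$.

The auxiliary electron at $x$ has an idle orbital $0$ and active orbitals
$(a,j)$, $1\le j<k$.
Let $\cN_x$ project onto the active ones, and let $\cN=\sum\cN_x$.
For a state with components $\psi_0$ and $\psi_{aj}$ we define $F_x$ by
\[
\langle\psi|F_x|\psi\rangle=\sum_akw_a\sum_{j=1}^k
\|\psi_{aj}-R_{aj}\psi_{a,j-1}\|^2,\qquad
\psi_{a0}=\psi_{ak}=\lambda\psi_0~. \tag{3.7}
\]
Because the $R_{aj}$ are unitary, each term of $F_x$ is an auxiliary bilinear
times at most one reflection.
So $F_x$ contains only one-body and two-body terms.

In powers of $\lambda$ we have
$F_x=G_x+\lambda(B_x+B_x^\dagger)+\lambda^2I_x$.
Here $I_x$ acts on the idle orbital, and $B_x$ takes it to the active ones.
The operator $G_x$ acts on the active orbitals and is unitarily equivalent to a
sum of Dirichlet Laplacians, so $G_x\ge\gamma_0\cN_x$ with $\gamma_0>0$.
The minimum of the sum over $j$ at fixed $\psi_0$ is
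$\lambda^2\|(1-\Omega_a)\psi_0\|^2/k$.
Hence, on the idle orbital,
\[
I_x-B_x^\dagger G_x^{-1}B_x=h_x~. \tag{3.8}
\]

We apply a local Schrieffer--Wolff transformation$^{21}$ to $\sum F_x$.
Expand each local operator in products of the auxiliary matrices
$1$, $|v\rangle\langle0|$, $|0\rangle\langle v|$ and $|v\rangle\langle v'|$,
with $v,v'$ active.
We call a term {\it plain} if it contains only 1's, and {\it creating} if it
contains factors $|v\rangle\langle0|$ and otherwise only 1's.
Terms which are neither plain, nor creating, nor adjoint to a creating term are
{\it mixed}.
A mixed term satisfies $O=\cN_yO\cN_z$ for some $y,z$ in its support, so that
$\pm(O+O^\dagger)\le\|O\|(\cN_y+\cN_z)$.

Let $G=\sum G_x$, and let $O$ be a creating term which activates the set $A$ of
sites.
Put $S=(\sum_{x\in A}G_x)^{-1}O$.
This is local, and
\[
[G,S]=O+\sum_{y\notin A}[G_y,S]~, \tag{3.9}
\]
where the last sum is finite and mixed.
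Thus the creating terms of order $\lambda^j$ and their adjoints are removed by
conjugation with $\exp(\lambda^j\sum(S-S^\dagger))$, and lower orders are not
changed.

The plain part of an operator is its expectation with all sites idle.
It vanishes at first order.
At second order, with $A_1=\sum(G_x^{-1}B_x-{\rm h.c.})$ and $B=\sum B_x$, it is
the idle expectation of
$\sum I_x+[A_1,B+B^\dagger]+\frac12[A_1,[A_1,G]]$.
This equals $\sum(I_x-B_x^\dagger G_x^{-1}B_x)=\sum h_x$.
After 26 steps we have a unitary $\cU$ with
\[
\cU\Big(\lambda^{-2}\sum_xF_x\Big)\cU^\dagger
=\lambda^{-2}(G+\lambda\cM)+\sum_xh_x+\lambda h'+\lambda^{25}\cR~. \tag{3.10}
\]
Here $\cM$ is mixed and $h'$ is plain, and both have finite range.
The Taylor remainder $\cR$ is an integral of finite-range terms evolved for
bounded times by finite-range generators, so its tails decay faster than
exponentially.
For $\lambda\le1$ the strengths of $\cM$, $h'$ and $\cR$ are bounded by a
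constant depending on $g$, and $\pm\cM\le C\cN$.

\medskip\noindent
{\it The energy gap.}
We extend the right side of Eq.~(3.10) to the infinite-dimensional sites.
For $h_x$ we use Eq.~(3.3), and we leave the part $\gamma_0\cN_x$ of $G_x$ as it
is.
Every other term is multiplied by the $Q_y$ on its support.
Before this, the terms of $\cR$ are decomposed into pieces supported on squares
by normalized partial traces.
The extension commutes with all $Q_y$, and it preserves $G\ge\gamma_0\cN$ and
$\pm\cM\le C\cN$.

By Eq.~(2.15), the projections $\pi_x=\Pi_x(1-\cN_x)$ form a frame.
By Eq.~(3.5), $H_0=\sum h_x^0+\cN$ is $\frac12$-adapted to it.
Neither $\zeta$ nor the strength $J_0$ of $H_0$ depends on $g$.
We choose $g$ large and then $\lambda$ small, so that by Eq.~(3.4) the Lemma
applies to
\[
H_1=\sum_xh_x+\lambda h'+\cN \tag{3.11}
\]
as a perturbation of $H_0$.
Then $H_1$ is $\frac14$-adapted to the projections $\cV_1\pi_x\cV_1^\dagger$.
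By (i) with $r'=r/2$ and Eq.~(2.15), these again form a frame, with a $\zeta$
independent of $\lambda$.

Let $P_1$ be their product.
It commutes with $Q_x$ and $\cN_x$, because $H_1$ does.
By (ii), the projections $(1-Q_x)P_1$ and $\cN_xP_1$ have norm at most
$\epsilon+C\eta J_0^2$, which we can make less than 1.
So they vanish.
The ground states of $H_1$ thus lie exactly in the electron Fock space, with
all sites idle.

For small $\lambda$ the operator $\lambda^{-2}(G+\lambda\cM)-\cN$ is positive,
and it annihilates $P_1$.
Adding it to $H_1$ gives a Hamiltonian which is still $\frac14$-adapted to the
new frame, and whose strength is $J=O(\lambda^{-2})$.
The remaining term of Eq.~(3.10) has strength $O(\lambda^{25})$, while the
threshold $cJ^{-12}$ is of order $\lambda^{24}$.
We may therefore apply the Lemma a second time, obtaining a unitary $\cV_2$.
A sufficiently small chemical potential can be included in this perturbation.
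By (iii), $\cV_2$ commutes with all $Q_x$, and both unitaries conserve charge.

Restricting to the electron states, we conclude that $\lambda^{-2}\sum F_x$ has
a gap $\frac18$, up to a negligible error, above the range of
\[
P_{lat}=\cU^\dagger\cV_2\cV_1\,P\,\cV_1^\dagger\cV_2^\dagger\cU~. \tag{3.12}
\]
In this formula $P$ includes the projection onto idle sites.
These $d$ states have $g+1$ electrons per site.
All three unitaries are quasi-local, so Eq.~(2.15) shows that a local operator
is a scalar between these states up to a negligible error.

So far each site has had exactly one auxiliary electron.
This is enforced by taking
\[
H_{lat}=\lambda^{-2}\sum_xF_x+\Lambda\sum_x(N_x^{aux}-1)^2~. \tag{3.13}
\]
Each $N_x^{aux}$ is conserved.
Suppose that $j$ sites have a wrong number.
Deleting their terms $F_x$ changes the lowest energy by at most $Cj$, both in
this sector and in the correct one, and it makes the two sectors agree apart
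from the penalty.
So for large $\Lambda$ all wrong sectors lie above the gap.

\medskip\noindent
{\it The Landau level.}
For each $\nu_j$ we now have a finite-range two-body Hamiltonian
$H^{(j)}_{lat}$.
Let it have $o_j$ orbitals and $e_j$ electrons per site, and let $\kappa_j$ be
its value of $\kappa$.

The magnetic translations of a square lattice with $N_0$ flux quanta per cell
commute.
They decompose the lowest Landau level into a bundle of rank $N_0$ over the
Brillouin zone, with Chern number 1.$^{22}$
Complex vector bundles on a two-torus are classified by their rank and Chern
number, and all values occur for rank at least one.
We can therefore split this bundle orthogonally as
\[
{\cal F}_1\oplus{\cal E}_1\oplus\cdots\oplus{\cal F}_s\oplus{\cal E}_s
\oplus{\cal F}_{s+1}~. \tag{3.14}
\]
Here ${\cal E}_j$ is trivial of rank $o_j$.
The ranks $f_i$ and the Chern numbers $c_i$ of the ${\cal F}_i$ are fixed by
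\[
\sum_{i\le j}f_i+\sum_{i<j}o_i+e_j=N_0\nu_j~,\qquad
\sum_{i\le j}c_i=\nu_j-\kappa_j~, \tag{3.15}
\]
and ${\cal F}_{s+1}$ takes what is left.
The $c_i$ are integers by Eq.~(2.1).
The $f_i$ are positive integers when $N_0$ is a large multiple of all the
denominators.

The Bloch projection of the Landau level is real-analytic.
By Gaussian smoothing, projection and orthonormalization, we may take the
splitting and orthonormal bases of the ${\cal E}_j$ to be real-analytic too.
Then each ${\cal E}_j$ has $o_j$ exponentially localized Wannier orbitals per
cell, and all the projections have exponentially decaying kernels.
We write $H^{(j)}_{lat}$ in the orbitals of ${\cal E}_j$ and define
\[
H=\sum_{j=1}^s\Big(H^{(j)}_{lat}+2j\,\Omega\,N[{\cal E}_j]\Big)
+\sum_{j=1}^{s+1}(2j-1)\,\Omega\,N[{\cal F}_j]~, \tag{3.16}
\]
where $N[\cdot]$ counts the electrons in a subbundle.
This is the Hamiltonian of the Theorem.

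On the torus the allowed Bloch momenta are shifted by $\theta/L$.
The periodized Wannier orbitals are orthonormal and periodic in $\theta$, and
in them $H^{(j)}_{lat}$ takes its twisted form.
The summands of Eq.~(3.16) act on separate factors of the Fock space.

A finite-range number-conserving Hamiltonian differs from its vacuum energy by
at most $C$ times the number of electrons.
It likewise differs from its completely filled energy by at most $C$ times the
number of holes.
Take $\Omega$ large and $\mu$ close to $2j\Omega$.
Then the summands of Eq.~(3.14) to the left of ${\cal E}_j$ are completely
filled and those to the right are empty, each with a gap.
On ${\cal E}_j$ there remains $H^{(j)}_{lat}$ with a small chemical potential.
By Eq.~(3.15) the electron number is $\nu_jN_0L^2$.
This proves (a).
Statement (b) follows from the remark after Eq.~(3.12), since a field operator
has exponentially decaying components along the Wannier orbitals and the other
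factors are in unique states.

\bigskip
\leftline{4. HALL CONDUCTANCE AS A CHERN NUMBER}
\bigskip

We first calculate the Chern number for $H_{com}$.
If $\psi_1,\dots,\psi_d$ is a basis of ground states at $\theta=0$, then the
vectors $R(\theta)\psi_i$ form a continuous basis over the whole
$\theta$-plane.
Increasing $\theta_j$ by one adds $k^j$ to $\xi$.
By Eqs.~(2.10) and (2.18), this multiplies $R(\theta)$ on the right by
$\e(-\frac12\omega(\xi,k^j))W(-k^j)$.
Equation (2.12) gives $\omega(k^1,k^2)=-\kappa$, and hence
\[
\begin{array}{l}
R(\theta_1+1,\theta_2)=R(\theta)\,\e(-\frac12\kappa\theta_2)\,W(-k^1)~,\\[1mm]
R(\theta_1,\theta_2+1)=R(\theta)\,\e(+\frac12\kappa\theta_1)\,W(-k^2)~.
\end{array} \tag{4.1}
\]
On the ground states the $W(-k^j)$ are constant $d\times d$ matrices.
So the determinant line bundle has the transition functions
$\e(-d\kappa\theta_2/2)$ and $\e(d\kappa\theta_1/2)$, up to constants.
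Their total winding is
\[
{\rm Ch}(H_{com})=d\kappa~. \tag{4.2}
\]
The sign in Eq.~(4.2) is a matter of orientation and does not depend on $K$.
A reflection of the lattice reverses it.
We orient the lattice in the plane so that Eq.~(4.2) holds in the convention in
which the filled Landau level has Chern number $+1$.

Every twisted term of Sec.~3 is periodic and strongly continuous in $\theta$.
The same is therefore true of $\cU$ and, by (iii), of $\cV_1$ and $\cV_2$.
Thus Eq.~(3.12) is an isomorphism of vector bundles over the $\theta$-torus,
and $H_{lat}$ also has the Chern number $d\kappa$.

The ground states of $H$ are those of $H^{(j)}_{lat}$, multiplied by the Slater
determinant of the filled subbundles.
As $\theta$ runs over its torus, the $L^2$ allowed momenta cover the Brillouin
zone once.
So this determinant forms a line bundle with Chern number $\sum_{i\le j}c_i$.
Using Eq.~(3.15) we obtain
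\[
{\rm Ch}=d\kappa_j+d\sum_{i\le j}c_i=d\nu_j~,\qquad
\sigma=\frac{e^2}{h}\,\nu_j~. \tag{4.3}
\]
This proves (c) and completes the proof of the Theorem.

\bigskip
\leftline{5. CONCLUSION}
\bigskip

We have constructed a short-range two-body Hamiltonian, Eq.~(3.16), which shows
the FQHE at any prescribed finite set of fractions.
No assumption like that of Ref.~3 on the dependence of the couplings on $N$ and
$N_e$ is needed, because the chemical potential alone selects the fraction.
For odd $q$ the degeneracy is reduced from $q!/p!(q-p)!$ to its least possible
value $q$.
The ingredients are the commuting model of Eq.~(2.14), the truncation of
Eq.~(3.3) and the couplings of Eq.~(3.7).
The results are the ground states of Eq.~(3.12), their gap, and the conductance
of Eq.~(4.3).
Equation (3.13) also gives a model with finitely many states per site, as asked
for in Ref.~14.
The following questions remain open.

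\medskip
(1) The two-body kernel is not of density-density form, and we have not
estimated $N_0$ or the ratio of the gap to the couplings.
The construction does not explain why the Coulomb interaction favours the
fractions (1.2).

\medskip
(2) Only a lattice of magnetic translations is preserved.
Accordingly the equality of $\sigma h/e^2$ and $\nu$ is arranged through
Eq.~(3.15).
A fully translation-invariant Hamiltonian with a proven gap at $2/5$ would be
of interest.

\medskip
(3) The plateaux found here are plateaux in the chemical potential.
Plateaux in the density require localized quasi-particles, which we have not
treated.

\bigskip
\leftline{APPENDIX}
\bigskip

We prove the Lemma, using two standard results.
They hold for bounded interactions on sites of any dimension and for even
fermionic interactions.$^{23}$
Their proofs use locality only through the commutation of even operators with
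disjoint supports.

The first is the Lieb--Robinson bound.
Under an interaction of strength $J$, an even operator $O$ supported in
$B_r(x)$ evolves in time $t$ to within
$C(1+r)^2\|O\|\exp(CJ|t|-r'/C)$ of an operator supported in $B_{r+r'}(x)$.
For a time-dependent interaction with bounded terms and rapid tails, and for
$|t|\le1$, the same holds with a rapid function of $r'$ in place of the
exponential.

The second is the spectral flow.$^{24}$
Let $H_s=H+sV$, and let $\tau^s_t$ be its Heisenberg evolution.
Suppose that the $d$ lowest eigenvalues are separated from the rest by at least
$\gamma/4$ for $0\le s\le s_0$.
Then their spectral projection is $\cV_sP\cV_s^\dagger$, where $\cV_0=1$ and
\[
\frac{d\cV_s}{ds}=i\sum_xK_x\,\cV_s~,\qquad
K_x=\int dt\;w_1(t)\,\tau^s_t(v_x)~. \tag{A.1}
\]
The real function $w_1$ depends only on $\gamma$ and is bounded by a rapid
function of $|t|$.

Let $s_0\le1$ be the largest value up to which this separation holds.
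In what follows $\zeta$ denotes various rapid functions, depending only on
$\gamma$ and on the original $\zeta$.
By the Lieb--Robinson bound, $\|K_x\|\le C\eta$, and $K_x$ lies within
$\eta\zeta(r/J)$ of an operator supported in $B_r(x)$.
Group the sites into blocks of side comparable to $J$.
The generator then has rapid tails and terms of size $C\eta J^2\le1$.
This gives (i) and (ii) for $\cV_s$.
Property (iii) is read off from Eq.~(A.1).

Choose a real even Schwartz function $w$ with integral 1 whose Fourier
transform is supported in $(-\gamma/4,\gamma/4)$.
Put ${\cal T}_s(O)=\int dt\,w(t)\tau^s_t(O)$.
Then ${\cal T}_s(H_s)=H_s$, and every ${\cal T}_s(O)$ commutes with
$\cV_sP\cV_s^\dagger$.
Writing $H=\sum h_x$, we have
\[
\cV_s^\dagger H_s\cV_s=H+\sum_x\Phi_x~,\qquad
\Phi_x=\cV_s^\dagger{\cal T}_s(h_x+sv_x)\cV_s-{\cal T}_0(h_x)~, \tag{A.2}
\]
and each $\Phi_x$ commutes with $P$.

Duhamel's formula and the Lieb--Robinson bound give
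\[
\|\tau^s_t(h_x)-\tau^0_t(h_x)\|\le C\eta J|t|(1+J|t|)^2 .
\]
Conjugation by $\cV_s$ changes an operator of norm $CJ$, localized on the scale
$J$, by at most $C\eta J^3$.
Hence $\|\Phi_x\|\le C\eta J^3$.
In addition, $\Phi_x$ lies within $J\zeta(r/J)$ of an operator supported in
$B_r(x)$.

Let $\Psi_x=\Phi_x-\langle\Phi_x\rangle$.
Equation (3.1) at the largest radius shows that
$\|\Psi_xP\|=\|P\Psi_xP\|\le J\zeta(L/J)$, which is negligible.
Next apply Eq.~(3.1) to the square of the local approximation of $\Psi_x$.
This gives $\|\Psi_xP_{x,r}\|\le J\zeta(r/J)$ for
$r\le\rho:=2\lfloor L/8\rfloor$.
Set $P_{x,-1}=1$.
The geometric mean of our two bounds is
\[
\|\Psi_xP_{x,r-1}\|\le\epsilon_r:=\sqrt\eta\,J^2\zeta(r/J)~,\qquad
0\le r\le\rho+1~. \tag{A.3}
\]

The projections $E_r=P_{x,r-1}-P_{x,r}$ for $0\le r\le\rho$, together with
$E_{\rho+1}=P_{x,\rho}$, add up to 1.
By Eq.~(A.3), $\|E_r\Psi_xE_{r'}\|\le\sqrt{\epsilon_r\epsilon_{r'}}$.
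The Schwarz inequality then yields
\[
|\langle\psi|\Psi_x|\psi\rangle|\le
\Big(\sum_r\sqrt{\epsilon_r}\Big)\sum_r\sqrt{\epsilon_r}\,\|E_r\psi\|^2 .
\tag{A.4}
\]
For $r\le\rho$ we have $E_r\le\sum_{y\in B_r(x)}(1-\pi_y)$, and the term
$r=\rho+1$ is negligible.
On summing over $x$, each $y$ is counted $(2r+1)^2$ times.
The two sums over $r$ contribute the factors $J$ and $J^3$, so that
\[
\pm\sum_x\Psi_x\le C\sqrt\eta\,J^6\sum_y(1-\pi_y)+{\rm negligible}~. \tag{A.5}
\]
For $\eta\le cJ^{-12}$ with $c$ small, the coefficient is at most $\gamma/2$.
By Eqs.~(3.2) and (A.2), $\cV_s^\dagger H_s\cV_s$ is then $\gamma/2$-adapted for
all $s\le s_0$.
For large $L$ its gap at $s_0$ exceeds $\gamma/4$, so continuity in $s$ forces
$s_0=1$.
The Lemma follows with $\cV=\cV_{s=1}$.

\bigskip
\leftline{REFERENCES}
\begin{enumerate}
\item J. K. Jain, {\it Phys. Rev. Lett.} {\bf 63}, 199 (1989).
\item Q. Niu, D. J. Thouless, and Y.-S. Wu, {\it Phys. Rev.} {\bf B31}, 3372
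(1985).
\item M.-H. Chung, {\it Many Particle Hamiltonian for the Fractional Quantum
Hall Effect}, preprint EFI 92-47 (1993).
\item F. D. M. Haldane, {\it Phys. Rev. Lett.} {\bf 51}, 605 (1983).
\item R. B. Laughlin, {\it Phys. Rev. Lett.} {\bf 50}, 1395 (1983).
\item OpenAI, {\it A Fock-space inequality and the Laughlin spectral gap} and
{\it Uniform Stability of the Spherical Laughlin Gap}, preprints,
github.com/openai/math (2026).
\item M. G. Scheer and E. Khalaf, arXiv:2610.18854.
\item {\it A spectator-oscillator proof of a spectral gap for the bosonic
Moore-Read parent Hamiltonian}, arXiv:2612.41373.
\item S. Bandyopadhyay, G. Ortiz, Z. Nussinov, and A. Seidel,
{\it Phys. Rev. Lett.} {\bf 124}, 196803 (2020).
\item T. Shi and J. Xue, arXiv:2611.02429.
\item {\it The neutral gap and topological triviality of the Laughlin state on
a thin torus}, arXiv:2612.19449.
\item A. Kapustin and L. Fidkowski, arXiv:1810.07756.
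\item M. DeMarco and X.-G. Wen, arXiv:2102.13057.
\item Z. Han and J.-Y. Chen, arXiv:2107.02817 and arXiv:2208.13785.
\item J. C. Magdalena de la Fuente, T. D. Ellison, M. Cheng, and
D. J. Williamson, arXiv:2411.04993.
\item M. Levin, F. J. Burnell, M. Koch-Janusz, and A. Stern, {\it Phys. Rev.}
{\bf B84}, 235145 (2011).
\item X.-G. Wen and A. Zee, {\it Phys. Rev.} {\bf B46}, 2290 (1992).
\item G. W. Mackey, {\it Duke Math. J.} {\bf 16}, 313 (1949).
\item S. Bravyi and M. B. Hastings, {\it Commun. Math. Phys.} {\bf 307}, 609
(2011); S. Michalakis and J. P. Zwolak, {\it ibid.} {\bf 322}, 277 (2013).
\item J. Kempe, A. Kitaev, and O. Regev, {\it SIAM J. Comput.} {\bf 35}, 1070
(2006); R. K\"onig, arXiv:0901.1333.
\item S. Bravyi, D. P. DiVincenzo, and D. Loss, {\it Ann. Phys.} {\bf 326},
2793 (2011).
\item D. J. Thouless, M. Kohmoto, M. P. Nightingale, and M. den Nijs,
{\it Phys. Rev. Lett.} {\bf 49}, 405 (1982).
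\item B. Nachtergaele, R. Sims, and A. Young, {\it J. Math. Phys.} {\bf 60},
061101 (2019); {\it Contemp. Math.} {\bf 717}, 93 (2018).
\item M. B. Hastings and X.-G. Wen, {\it Phys. Rev.} {\bf B72}, 045141 (2005);
S. Bachmann, S. Michalakis, B. Nachtergaele, and R. Sims,
{\it Commun. Math. Phys.} {\bf 309}, 835 (2012).
\end{enumerate}

\end{document}
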